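\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\IP}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\aA}{{\mathcal A}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\PPPP}{{\mathfrak P}}
\newcommand{\sP}{{\mathsf P}}
\newcommand{\tO}{\widetilde O}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem*{mta}{Theorem A}
\newtheorem*{mtb}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
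\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Control and mixing for damped 2D Navier--Stokes equations, uniformly in the viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 2D Navier--Stokes equations on the torus with linear friction and bounded random kicks. The friction may be arbitrarily weak and the kicks arbitrarily strong. The spectrum of the kicks need not be adapted to the friction: any power law $|k|^{-s}$ with $3<s\le5$ is allowed for their vorticity. We prove exponential mixing with constants that do not depend on the viscosity $\nu\in[0,1]$. The Euler equations are included, and the stationary measures converge at a power rate as $\nu\to0$. The main step is a mean-square Foia\c s--Prodi estimate in which the number of modes is independent of~$\nu$. It rests on a sharp bound for a negative moment of the derivative of the Lagrangian flow, which is obtained from a self-improving control argument.
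\end{abstract}

\tableofcontents

\section{Introduction}
\label{s1}
This paper makes two points. A randomly stirred plane fluid with friction is governed, on average, by finitely many modes, and their number stays bounded as the viscosity goes to zero. As a consequence, the fluid forgets its initial state at an exponential rate that does not depend on the Reynolds number. We work on the torus $\T^2=\R^2/2\pi\Z^2$ with the vorticity equation
\begin{gather}
\p_t\omega+u\cdot\nabla\omega+\gamma\omega-\nu\Delta\omega=\sum_{n\ge0}\eta_n(x)\,\delta(t-n),\qquad u=\nabla^\perp\Delta^{-1}\omega,\label{1.1}\\
\omega(0)=\omega_0.\label{1.2}
\end{gather}
Here $\gamma>0$ is the coefficient of friction, $\nu\in[0,1]$ is the viscosity, and $\omega_0,\eta_n$ have zero mean. Solutions are continuous from the left, so that $\omega(n+)=\omega(n)+\eta_n$. For $\omega_0\in L^\infty$ the problem has a unique solution with bounded vorticity; for $\nu=0$ this is Yudovich's theorem~\cite{Yud}. We measure vorticities in the energy norm $\|\omega\|=\|u\|_{L^2}$ and write~$\sP_N$ for the projection to the Fourier modes with $|k|\le N$. The kicks are subject to two conditions, made precise in Section~\ref{s2.1}.

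\begin{description}
\item[\sl Independence.] The kicks $\eta_n$ are i.i.d.\ and bounded in~$C^1$. Their Fourier coefficients are independent and have regular densities.
\item[\sl Non-degeneracy.] The amplitude of the mode~$k$ is at least of order $|k|^{-5}$.
\end{description}

No relation between $\gamma$ and the kicks is assumed. Our first result says that a control which equalises the first~$N$ modes of two solutions brings them together almost at the rate of friction.

\begin{mta}
For any $\gamma'<\gamma$ and any bounded subset~$K$ of a H\"older space there are integers $T,N\ge1$ with the following property. Let $\nu\in[0,1]$, and let $\omega,\omega'$ be solutions of~\eqref{1.1} with the same kicks, issued from $\omega_0,\omega_0'\in K$. If $\sP_N\omega_0=\sP_N\omega_0'$, then
\begin{equation}\label{1.3}
\E\,\|\omega'(T)-\omega(T)\|^2\le e^{-2\gamma'T}\|\omega_0'-\omega_0\|^2 .
\end{equation}
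\end{mta}

For $\nu>0$, a pathwise estimate of this type goes back to Foia\c s and Prodi~\cite{FP}, with $N\to\infty$ as $\nu\to0$. One cannot expect a pathwise estimate that is uniform in~$\nu$, because the Euler equations amplify some arbitrarily short waves near hyperbolic trajectories of particles~\cite{FV}. Theorem~A shows that this amplification is rare enough to be harmless.

The states $\omega(n)$ form a Markov chain. Our second result concerns its behaviour for large~$n$.

\begin{mtb}
For every $\nu\in[0,1]$ the chain has a unique stationary measure~$\mu_\nu$. There are $C,c>0$, independent of~$\nu$, such that
\begin{align}
\Bigl|\E\,F(\omega(n))-\int F\,d\mu_\nu\Bigr|&\le C\bigl(1+\|\omega_0\|_\infty\bigr)e^{-cn},\label{1.4}\\
\Bigl|\int F\,d\mu_\nu-\int F\,d\mu_0\Bigr|&\le C\nu^{c}\label{1.5}
\end{align}
for all $n\ge0$, $\omega_0\in L^\infty$, and all functions~$F$ that are $1$-Lipschitz for the energy norm.
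\end{mtb}

For a fixed $\nu>0$, the ergodic theory of the Navier--Stokes system began with~\cite{FM,KS00,EMS,BKL} and is presented in the book~\cite{KS12}. Noises that are degenerate in Fourier space were treated in~\cite{HM06,HM08}, and noises localised in physical space in~\cite{Shi,LXZ}. These proofs use parabolic smoothing, and their constants degenerate as $\nu\to0$. The relevance of the inviscid limit of the damped equation to 2D turbulence is explained in~\cite{Kup}. Constantin, Glatt-Holtz and Vicol~\cite{CGV} proved unique ergodicity when the dissipation is any positive power of the Laplacian. For pure friction and white noise, Bessaih and Ferrario obtained inviscid limits of stationary solutions~\cite{BF14} and the existence of a stationary measure~\cite{BF20}. The closest result to ours is due to Bai, Feng and Zhao~\cite{BFZ}, who proved exponential mixing for the Euler equations with bounded noise when the friction is sufficiently large; see also~\cite{KTW}. They need no non-degeneracy, since strong friction keeps the gradient of the vorticity bounded and dominates the nonlinearity. That mechanism is not available in Theorem~B.

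Several ideas are borrowed. The general plan, in which a finite-dimensional control produces squeezing and is then absorbed into the noise, is that of Shirikyan~\cite{Shi}; for kicks it goes back to~\cite{KS01}. The distance used in Section~\ref{s4.2} comes from~\cite{HM08}. High-frequency estimates in negative Sobolev norms, averaged over a random diffeomorphism, appear in~\cite{BFP,DD}, and Proposition~\ref{p5.1} is an elementary version of them. The analogue of Theorem~\ref{t2.5} for non-degenerate stochastic flows is classical~\cite{BS}, and our use of a perturbation of definite sign resembles Wegner's estimate~\cite{Weg}. The new difficulty is that the flow depends on the noise through a chaotic infinite-dimensional system without smoothing.

Let us also say what is not proved. We treat neither white noise nor noise localised in space. Our argument does not reach spectra that decay faster than~$|k|^{-5}$, although it does allow finite-dimensional kicks whose dimension depends on~$\gamma$ but not on~$\nu$.

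\smallskip
Section~\ref{s2} contains the precise statement and the three ingredients of its proof. Two control problems, one for the velocity field and one for a tangent vector carried by the flow, are studied in Section~\ref{s3}. They are combined in Section~\ref{s4}. The appendix contains the a priori estimates and two auxiliary facts.

\subsection*{Notation}
$H$ is the space of distributions in $H^{-1}(\T^2)$ with zero mean. Its norm is
$$
\|\omega\|=\|\nabla\Delta^{-1}\omega\|_{L^2}=\min\{\|g\|_{L^2}:\diver g=\omega\}.
$$
Operator norms, distances and Borel sets refer to~$H$. A subset of~$H$ is called {\it regular\/} if it is bounded in the H\"older space~$C^a$ for some $a\in(0,1)$.

\smallskip\noindent
$\KK$ is the Biot--Savart kernel, so that $u=\KK*\omega$. It has zero mean, satisfies $|\nabla^j\KK(y)|\le C_j|y|^{-1-j}$, and near the origin differs from the kernel of the plane by a smooth function.

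\smallskip\noindent
$J$ is the rotation through~$\pi/2$, $\nabla^\perp=J\nabla$, and $a\wedge b=a_1b_2-a_2b_1$. Thus $a\wedge Jb=a\cdot b$. For $M\in{\rm SL}_2(\R)$ we have $|M^{-1}|=|M|$ and $|M^{-\top}k|=|MJk|$.

\smallskip\noindent
$\{e_k\}$, $k\in\Z^2\setminus\{0\}$, is the real trigonometric basis: of $e_k$ and~$e_{-k}$, one is $\cos(k\cdot x)$ and the other is $\sin(k\cdot x)$.

\section{Main result and scheme of its proof}
\label{s2}
\subsection{Exponential mixing}
\label{s2.1}
We impose the following hypotheses.

\begin{description}
\item[(H1) Structure of the noise.] The kicks have the form
$$
\eta_n=\sum_k b_k\xi_{nk}e_k,\qquad b_k\ge0,\qquad B:=\sum_k(1+|k|)b_k<\infty .
$$
The random variables $\xi_{nk}$ are independent and have a common density~$\rho$ such that $0\in\supp\rho\subset[-1,1]$ and $\sqrt\rho\in H^1(\R)$.
\item[(H2) Non-degeneracy.] There is $b>0$ such that $b_k\ge b|k|^{-5}$ for all~$k$.
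\end{description}

In particular, $\|\eta_n\|_{C^1}\le B$. We write $\FF_n=\sigma(\eta_0,\dots,\eta_{n-1})$ and $\sP_\infty=I$. By a stationary measure we mean an invariant Borel probability measure on~$H$ that is concentrated on~$L^\infty$.

\begin{theorem}\label{t2.1}
Let $\gamma>0$, and let {\rm(H1)} and {\rm(H2)} hold. Then there are $N,C,c>0$ and a regular set~$\XX$ such that, for every $m\in[N,\infty]$ and $\nu\in[0,1]$, the Markov chain defined by~\eqref{1.1} with the kicks $\sP_m\eta_n$ has the following properties.
\begin{description}
\item[Existence and uniqueness.] It has exactly one stationary measure~$\mu_\nu$, and this measure is supported by~$\XX$.
\item[Exponential mixing.] Inequality~\eqref{1.4} holds.
\item[Inviscid limit.] Inequality~\eqref{1.5} holds.
\end{description}
\end{theorem}

Theorem~B is the case $m=\infty$.

\begin{example}
Let $b_k=b|k|^{-s}$ with any $b>0$ and $3<s\le5$, and let $\rho\in C^2(\R)$ be a density with $0\in\supp\rho\subset[-1,1]$. Then $\sqrt\rho$ is Lipschitz, and the theorem applies for every $\gamma>0$. For $s=5$ the vorticity of the kicks belongs to~$H^r$ for all $r<4$, which is more than the spatial regularity required in~\cite{BF20,BFZ}. Finitely many~$b_k$ may be increased at will, and the kicks need not be centred.
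\end{example}

\subsection{Three ingredients}
\label{s2.2}
The first ingredient is deterministic. Any friction prevents the Lipschitz norm of the velocity from growing.

\begin{proposition}\label{p2.3}
Let $\gamma,B_1>0$. Consider all solutions of~\eqref{1.1} with $\nu\in[0,1]$ and $\|\eta_n\|_{C^1}\le B_1$.
\begin{itemize}
\item[\bf(i)] Those issued from a given regular set remain in a regular set for all $t\ge0$.
\item[\bf(ii)] There are $C,c>0$ and a regular set~$K_0$ such that, for all $\omega_0\in L^\infty$,
$$
\dist(\omega(n),K_0)\le C(1+\|\omega_0\|_\infty)e^{-cn}.
$$
\end{itemize}
\end{proposition}

The proof is in Section~\ref{s5.1}. In case~(i) the velocities are bounded in some~$C^{1+\alpha}$, and we denote by~$\lambda$ a bound for $\|\nabla u\|_\infty$. If~$\omega$ is such a solution and $\omega'$ is any solution with the same viscosity and the same kicks in $[s,t)$, the usual energy estimate gives
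\begin{equation}\label{2.1}
\|\omega'(t)-\omega(t)\|\le e^{\lambda(t-s)}\|\omega'(s)-\omega(s)\| .
\end{equation}

Now let $\nu=0$. Given $\omega_0$, a point $x_0\in\T^2$ and a unit vector~$\zeta$, we define
\begin{equation}\label{2.2}
\dot X_t=u(t,X_t),\qquad A_t=\nabla u(t,X_t),\qquad \p_tM_{s,t}=A_tM_{s,t},\qquad\zeta_t=M_{0,t}\zeta,
\end{equation}
where $X_0=x_0$ and $M_{s,s}=I$. For the untruncated kicks we set
$$
G(T,\omega_0)=\sup_{x_0,\zeta}\E\,|\zeta_T|^{-2}.
$$
If $M\in{\rm SL}_2(\R)$, the ellipse $\{|My|\le1\}$ has area~$\pi$. Hence the average of $|M\zeta|^{-2}$ over the unit circle equals~$1$, and $G\ge1$. The second ingredient says that $G$ controls the high modes.

\begin{proposition}\label{p2.4}
Let {\rm(H1)} hold. For any regular set~$K$ and any integer $T\ge1$ there is $N\ge1$ with the following property. If $\nu\in[0,1]$, $m\in[N,\infty]$, and $\omega,\omega'$ are the solutions with the kicks~$\sP_m\eta_n$ issued from points $\omega_0,\omega_0'\in K$ with $\sP_N\omega_0=\sP_N\omega_0'$, then
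\begin{equation}\label{2.3}
\E\,\|\omega'(T)-\omega(T)\|^2\le 6\,e^{-2\gamma T}G(T,\omega_0)\,\|\omega_0'-\omega_0\|^2 .
\end{equation}
\end{proposition}

The trivial bound $G\le e^{2\lambda T}$ makes~\eqref{2.3} useful only for strong friction. The third ingredient is the heart of the paper.

\begin{theorem}\label{t2.5}
Under Hypotheses {\rm(H1)} and {\rm(H2)}, for every regular set~$K$ we have
$$
\lim_{T\to\infty}\frac1T\log\sup_{\omega_0\in K}G(T,\omega_0)=0 .
$$
\end{theorem}

Theorem~A follows at once from Proposition~\ref{p2.4} and Theorem~\ref{t2.5}.

Here is the idea behind Theorem~\ref{t2.5}. For $\zeta_t$ to decay like $e^{-\chi t}$ up to time~$T$, the vector~$\zeta$ must lie within an angle $e^{-2\chi T}$ of the most contracted direction. We destroy this alignment by adding to the first kick a small vortex centred at~$x_0$. The danger is that the fluid amplifies the perturbation and reacts on the particle. If $G$ grows like $e^{\Lambda T}$ with $\Lambda>0$, then Proposition~\ref{p2.4} provides a control under which the mean energy of the perturbation grows with exponent at most $\max(\Lambda-2\gamma,0)$, up to a small error. This is just enough to neglect the reaction. We deduce that $G$ grows with an exponent smaller than~$\Lambda$, which is a contradiction.

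\section{Control problems}
\label{s3}
\subsection{Squeezing: proof of Proposition~\ref{p2.4}}
\label{s3.1}
All estimates and limits in this subsection are uniform in the initial states and, unless stated otherwise, in $\nu$, $m$ and the realisation of the kicks. Constants may depend on $K$ and~$T$.

\smallskip
{\it Step 1: Reduction to a passive scalar}. The difference $w=\omega'-\omega$ solves
$$
\p_tw+u\cdot\nabla w+\gamma w-\nu\Delta w=-\BB_tw,\qquad \BB_tw=\diver\bigl(\omega'(t)\,\KK*w\bigr).
$$
Let $W$ be a planar Brownian motion independent of the kicks, and let $\Phi_{s,t}$ be the flow of $dY=u(t,Y)\,dt+\sqrt{2\nu}\,dW$. The maps $\Phi_{s,t}$ preserve area, and by Proposition~\ref{p2.3} their derivatives are bounded in~$C^\alpha$ for $0\le s\le t\le T$. By the Feynman--Kac formula, the propagator of $\p_t+u\cdot\nabla-\nu\Delta$ is
\begin{equation}\label{3.1}
\LL_{s,t}w=\E_W\bigl(w\circ\Phi_{s,t}^{-1}\bigr).
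\end{equation}
For any area-preserving diffeomorphism~$\Phi$ we have
\begin{equation}\label{3.2}
(\diver g)\circ\Phi^{-1}=\diver\bigl((D\Phi\,g)\circ\Phi^{-1}\bigr).
\end{equation}
Thus $\LL_{s,t}$ is bounded in~$H$, and so is~$\BB_s$. We claim that
\begin{equation}\label{3.3}
\lim_{j\to\infty}\|\BB_s(I-\sP_j)\|=0,\qquad \lim_{N\to\infty}\|\sP_j\LL_{0,s}(I-\sP_N)\|=0\quad\text{for each $j$}.
\end{equation}
For the first relation, approximate $\omega'(s)$ uniformly by a mollification~$\varpi$ and note that $\|\nabla\varpi\cdot\KK*w\|\le C\|\varpi\|_{C^2}\|\KK*w\|_{H^{-1}}$. For the second, write $(\LL_{0,s}w,e_k)=\E_W(w,e_k\circ\Phi_{0,s})$ and note that the functions $e_k\circ\Phi_{0,s}$, $|k|\le j$, lie in a compact subset of~$H^1$.

By~\eqref{3.3}, $\|\BB_s\LL_{0,s}(I-\sP_N)\|\to0$ as $N\to\infty$. Since $w_0=\omega_0'-\omega_0$ satisfies $\sP_Nw_0=0$, the Duhamel formula and the Gronwall inequality give
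$$
\|w(T)-e^{-\gamma T}\LL_{0,T}w_0\|\le\e_N\|w_0\|,\qquad\e_N\to0 .
$$
It therefore suffices to show that $\E\|\LL_{0,T}w_0\|^2\le5G(T,\omega_0)\|w_0\|^2$ for large~$N$.

\smallskip
{\it Step 2: Small viscosity}. Let $\omega^0$ be the solution with $\nu=0$, $m=\infty$ and initial state~$\omega_0$. The energy estimate for $u-u^0$ gives
\begin{equation}\label{3.4}
\|\omega(t)-\omega^0(t)\|\le Ce^{Ct}\Bigl(\sqrt\nu+\sum_{|k|>m}b_k\Bigr),
\end{equation}
with $C$ independent of~$T$. By interpolation, $u\to u^0$ in~$C^1$, uniformly on $[0,T]$, as $\nu\to0$ and $m\to\infty$. Hence $\Phi_{0,T}$ converges in~$C^1$, in probability, to the flow of~$u^0$. Since the derivatives are bounded, there is $\nu_0>0$ such that
$$
\sup_{x,\,|\zeta|=1}\E\,\E_W|D\Phi_{0,T}(x)\zeta|^{-2}\le G(T,\omega_0)+1
$$
for $\nu\le\nu_0$ and large~$m$. By~\eqref{3.1}, Jensen's inequality and Proposition~\ref{p5.1}, we get $\E\|\LL_{0,T}w_0\|^2\le(2G+3)\|w_0\|^2\le5G\|w_0\|^2$ for large~$N$.

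\smallskip
{\it Step 3: Viscosity $\nu\ge\nu_0$}. The function $z(t)=\LL_{0,t}w_0$ satisfies
$$
\p_t\|z\|^2+2\nu\|z\|_{L^2}^2\le2\lambda\|z\|^2,
$$
and its $L^2$ norm does not increase. Hence $\|z(T)\|_{L^2}\le C\nu_0^{-1/2}\|w_0\|$. Together with the second relation in~\eqref{3.3}, this gives $\|z(T)\|\le\|w_0\|$ for large~$N$. \qed

\subsection{Steering a tangent vector}
\label{s3.2}
This subsection is deterministic, and $\nu=0$. Fix constants $\alpha\in(0,1)$, $C_0,\chi>0$, $\kappa\in(0,\chi/10]$ and a sequence $\e_T\to0$. For a large integer~$T$, set
\begin{equation}\label{3.5}
R=e^{-\kappa T},\qquad\sigma=R^{-\alpha}e^{-2\chi T},\qquad L=(R/\sigma)^{1/4}\ge e^{9\chi T/20}.
\end{equation}
We write $a\lesssim b$, or $a=\tO(b)$, if $|a|\le e^{o(T)}b$, where $o(T)$ depends only on the fixed data.

Let $\hat F\ge0$ be a non-zero smooth radial function on~$\R^2$ supported in $\{1\le|p|\le2\}$, and let $F(y)=\int\hat F(p)\cos(p\cdot y)\,dp$. The profile of our control is
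\begin{equation}\label{3.6}
f(y)=L^{-2}\sum_{k\in\Z^2}\hat F(k/L)\cos(k\cdot y)=\sum_{l\in\Z^2}F\bigl(L(y+2\pi l)\bigr),
\end{equation}
where the second equality is the Poisson formula.

Consider two solutions $\omega,\omega'$ on $[0,T]$ with the same initial state and with kicks $\eta_n,\eta_n'$. Assume that the $C^\alpha$ norms of the solutions and the $C^1$ norms of the kicks are at most~$C_0$. We define the objects~\eqref{2.2} for both solutions, with the same $x_0$ and~$\zeta$, and mark those of~$\omega'$ by a prime.

\begin{proposition}\label{p3.1}
Suppose that, for some $\theta\in[-1,1]$ and all $t\in[0,T]$, $1\le n<T$,
\begin{gather}
\bigl|\log|\zeta_t|+\chi t\bigr|\le\e_TT,\label{3.7}\\
\eta_0'-\eta_0=\theta\sigma f(\cdot-x_0),\qquad\|\eta_n'-\eta_n\|_\infty+\|\omega'(t)-\omega(t)\|\le C_0\sigma R^3.\label{3.8}
\end{gather}
Then the following assertions hold.
\begin{description}
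\item[Persistence.] There is an integer $T_1=\bigl(1-\frac{\alpha\kappa}{2\chi}\bigr)T+o(T)$, independent of the solutions, such that $|\zeta'_{T_1}|\lesssim e^{-\chi T_1}$.
\item[Transversality.] If $\zeta_t'$ also satisfies~\eqref{3.7}, then $|\theta|\lesssim R^\alpha$.
\end{description}
\end{proposition}

\begin{proof}
We shall establish the expansion
\begin{equation}\label{3.9}
A_t'-A_t=\theta\sigma e^{-\gamma t}\Gamma_t+\tO(\sigma R^\alpha e^{2\chi t}),\qquad
\Gamma_t=J\int\hat F(p)\frac{p_t\otimes p_t}{|p_t|^2}\,dp,
\end{equation}
where $p_t=M_{0,t}^{-\top}p$ and $0<t\le T$.

\smallskip
{\it Step 1: The flow near the particle}. In the orthonormal frames whose first vectors are $\zeta_s/|\zeta_s|$ and $\zeta_t/|\zeta_t|$, the matrix $M_{s,t}$ is triangular. Its diagonal entries are $(|\zeta_t|/|\zeta_s|)^{\pm1}$, and the remaining entry is bounded by $C\int_s^t|\zeta_t||\zeta_s||\zeta_\tau|^{-2}d\tau$. By~\eqref{3.7},
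\begin{equation}\label{3.10}
|M_{s,t}^{\pm1}|\lesssim e^{\chi(t-s)},\qquad0\le s\le t\le T.
\end{equation}
If $A_t$ is replaced by $A_t+E_t$, where $\sup|E_t|$ is exponentially small in~$T$, then by the Gronwall inequality $M_{s,t}^{\pm1}$ changes by $\tO(e^{\chi(t-s)}\sup|E_t|)$. We call this the {\it stability\/} of~\eqref{3.10}.

We view each solution from its own particle. Set
$$
\tilde\omega(t,y)=\omega(t,X_t+y),\qquad U(t,y)=u(t,X_t+y)-u(t,X_t),
$$
define $\tilde\omega',U'$ in the same way using~$X_t'$, and put $w=\tilde\omega'-\tilde\omega$ and $V=U'-U$. Then $\nabla V(t,0)=A_t'-A_t$ and
\begin{equation}\label{3.11}
V(t,x)=\int\KK_x(y)w(t,y)\,dy,\qquad\KK_x(y)=\KK(x-y)-\KK(-y).
\end{equation}
Let $\Phi_{s,t}$ now denote the flow of~$U$. It fixes the origin, and $|\nabla U(t,y)-A_t|\le C|y|^\alpha$. By stability and a continuity argument, a backward trajectory that starts at time~$t$ in the disc $|y|\le2Re^{-\chi t}$ stays within a distance $\tO(R)$ of the origin. Using stability again, we find $Q=e^{o(T)}\ge1$ such that, in this disc,
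\begin{equation}\label{3.12}
|D\Phi_{s,t}^{-1}(y)-M_{s,t}^{-1}|\lesssim R^\alpha e^{\chi(t-s)},\qquad|D\Phi_{s,t}^{-1}(y)|\le Qe^{\chi(t-s)}.
\end{equation}
Fix an integer $j_*>2+2\chi/(\alpha\kappa)$, and for $0\le j\le j_*$ define
$$
r_j(t)=(4Q)^{-j}Re^{-\chi t},\qquad\beta_j=\sup_{0\le t\le T}\ \sup_{0<|x|\le r_j(t)/2}e^{-2\chi t}\frac{|V(t,x)|}{|x|}.
$$
Then $\beta_0\le C$, and $\Phi_{s,t}^{-1}$ maps the disc $|y|\le2r_j(t)$ into the disc $|y|\le r_{j-1}(s)/2$. In Steps~2 and~3 we fix $j\ge1$ and write $\beta=\sigma+\beta_{j-1}$.

\smallskip
{\it Step 2: The distance between the particles}. Let $d_t=X_t'-X_t$ and $v=u'-u$. The field~$v$ is uniformly Lipschitz, so $\|v\|_\infty\le C\|v\|_{L^2}^{1/2}\le C\sigma^{1/2}R^{3/2}$. Moreover, $|\dot d_t-A_td_t|\le C|d_t|^{1+\alpha}+\|v\|_\infty$. As long as $|d_t|\le R$, stability gives
$$
|d_t|\lesssim e^{\chi T}\sigma^{1/2}R^{3/2}=R^{(3-\alpha)/2}.
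$$
Hence $|d_t|\le R$ on $[0,T]$. To improve this bound, we average the identity
$$
\dot d_t=u(t,X_t'+y)-u(t,X_t+y)+v(t,X_t'+y)-V(t,y)
$$
over the disc $|y|\le r_{j-1}(t)/2$. This gives
$$
|\dot d_t-A_td_t|\le CR^\alpha|d_t|+\frac{C\|v\|_{L^2}}{r_{j-1}(t)}+\beta_{j-1}e^{2\chi t}r_{j-1}(t)\le CR^\alpha|d_t|+\tO(\beta Re^{\chi t}).
$$
By stability,
\begin{equation}\label{3.13}
|d_t|\lesssim\beta Re^{\chi t}.
\end{equation}

\smallskip
{\it Step 3: Far field and near field}. Let $\psi$ be a smooth function equal to~$1$ for $|y|\le1$ and to~$0$ for $|y|\ge2$. Put $r=r_j(t)$ and $\psi_r=\psi(\cdot/r)$, and let $0<|x|\le r/2$. We split the kernel in~\eqref{3.11} into $(1-\psi_r)\KK_x$ and $\psi_r\KK_x$.

The gradient of the first part is supported in $|y|\ge r$ and bounded by $C|x||y|^{-3}$. Write
$$
w(t,y)=(\omega'-\omega)(t,X_t'+y)+\int_0^1d_t\cdot\nabla\omega(t,X_t+\tau d_t+y)\,d\tau
$$
and integrate by parts. In the second term we may subtract from~$\omega$ its value at $X_t+\tau d_t$. By~\eqref{3.8} and~\eqref{3.13},
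\begin{equation}\label{3.14}
\Bigl|\int(1-\psi_r)\KK_xw\,dy\Bigr|\le C|x|\bigl(r^{-2}\|v\|_{L^2}+r^{\alpha-1}|d_t|\bigr)\lesssim|x|\,\beta R^\alpha e^{2\chi t}.
\end{equation}

For the second part we use the equation
$$
\p_tw+U\cdot\nabla w+\gamma w=-\diver(\tilde\omega'V)+\sum_ng_n\,\delta(t-n),
$$
where $g_n(y)=\eta_n'(X_n'+y)-\eta_n(X_n+y)$. For any $\varphi\in C^1$, testing against $\varphi\circ\Phi_{s,t}$ yields
\begin{equation}\label{3.15}
\int\varphi\,w(t)=\sum_{n<t}e^{-\gamma(t-n)}\int\varphi\;g_n\circ\Phi_{n,t}^{-1}+\int_0^te^{-\gamma(t-s)}\int q_s\,Z_s\cdot\nabla\varphi\,dy\,ds .
\end{equation}
Here $q_s=\tilde\omega'(s)\circ\Phi_{s,t}^{-1}$, and the field $Z_s=(D\Phi_{s,t}V(s))\circ\Phi_{s,t}^{-1}$ is divergence free. By~\eqref{3.12}, for $|y|,|y'|\le2r$ we have
\begin{equation}\label{3.16}
|Z_s(y)|\lesssim\beta_{j-1}e^{2\chi t}|y|,\qquad|q_s(y)-q_s(y')|\lesssim R^\alpha\bigl(|y-y'|/r\bigr)^\alpha .
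\end{equation}
We apply~\eqref{3.15} to $\varphi=\psi_r\KK_x$. To justify this, cut off $\KK$ near its singularity; the bounds below are uniform in the cut-off, which can then be removed. Write $\varphi=\varphi_1+\varphi_2$ with $\varphi_1(y)=\KK(x-y)\psi(4(y-x)/|x|)$. Then
$$
|\nabla\varphi_1|\le C|y-x|^{-2}I_{\{|y-x|\le|x|/2\}},\qquad
|\nabla\varphi_2|\le C\min\bigl(|y|^{-2},|x||y|^{-3}\bigr)I_{\{|y|\le2r\}}.
$$
Since $\diver Z_s=0$, we may replace $q_s$ by $q_s-q_s(x)$ in the term with~$\varphi_1$, and by $q_s-q_s(0)$ in the term with~$\varphi_2$. By~\eqref{3.16}, the last term in~\eqref{3.15} is therefore $\tO(|x|\beta R^\alpha e^{2\chi t})$.

To treat the kicks we use the following consequence of inequality~\eqref{5.1} in the appendix:
\begin{equation}\label{3.17}
\|g\|_\infty\le a,\quad\|\nabla g\|_\infty\le e^{CT}a\quad\Longrightarrow\quad\Bigl|\int\KK_xg\,dy\Bigr|\lesssim a|x| .
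\end{equation}
Below it is applied with $a\ge e^{-CT}$ to functions with gradient at most~$e^{CT}$, so only the uniform norm needs checking. For $n\ge1$ we have $\|g_n\|_\infty\le C(|d_n|+\sigma R^3)\lesssim\beta Re^{\chi t}$. These kicks thus contribute $\tO(|x|\beta Re^{\chi t})$. Finally, $g_0=\theta\sigma f$. For $|y|\le2r$ and $z=LM_{0,t}^{-1}y$, inequalities~\eqref{3.10} and~\eqref{3.12} give
$$
|L\Phi_{0,t}^{-1}(y)-z|\lesssim R^\alpha e^{2\chi t}|z| .
$$
Since $F$ is a Schwartz function, \eqref{3.6} implies that $f(\Phi_{0,t}^{-1}(y))-F(z)=\tO(R^\alpha e^{2\chi t})$. Collecting the estimates, we obtain
\begin{equation}\label{3.18}
V(t,x)=\theta\sigma e^{-\gamma t}V_0(t,x)+\tO\bigl(|x|(\sigma+\beta_{j-1})R^\alpha e^{2\chi t}\bigr),
\end{equation}
where $V_0(t,x)=\int\KK_x(y)\psi_r(y)F(LM_{0,t}^{-1}y)\,dy$. By~\eqref{3.17}, $V_0(t,x)=\tO(|x|)$.

\smallskip
{\it Step 4: Proof of~\eqref{3.9}}. It follows from~\eqref{3.18} that $\beta_j\lesssim\sigma+R^\alpha\beta_{j-1}$. By the choice of~$j_*$, we get $\beta_{j_*-1}\lesssim\sigma$. Now take $j=j_*$ in~\eqref{3.18} and let $x\to0$. It remains to check that
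$$
\nabla V_0(t,0)=\Gamma_t+\tO(R^\alpha e^{2\chi t}).
$$
For $t\ge T/10$ this is clear, since both matrices are $\tO(1)$ and $R^\alpha e^{2\chi t}\ge1$. Let $t\le T/10$. Replacing $\KK$ by the kernel of the plane changes $\nabla V_0(t,0)$ by $O(r^2)$. For $|y|\ge r$ we have $L|M_{0,t}^{-1}y|\gtrsim e^{\chi T/10}|y|/r$ by~\eqref{3.5}, so removing~$\psi_r$ causes an error smaller than any power of~$e^{-T}$. What is left is the gradient at the origin of the plane velocity field with vorticity $\int\hat F(p)\cos(Lp_t\cdot y)\,dp$. This is~$\Gamma_t$.

\smallskip
{\it Step 5: Conclusion}. By~\eqref{3.9}, $|A_t'-A_t|\lesssim\sigma e^{2\chi t}$. We also have
\begin{equation}\label{3.19}
\zeta_t'=\zeta_t+\int_0^tM_{s,t}(A_s'-A_s)\zeta_s'\,ds .
\end{equation}
Hence $z(t)=\sup_{s\le t}e^{\chi s}|\zeta_s'|$ satisfies $z(t)\le e^{o(T)}(1+\sigma e^{2\chi t}z(t))$. Let $T_1$ be the largest integer for which the coefficient of $z(T_1)$ on the right is at most~$\frac12$. This proves the first assertion.

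Suppose now that $\zeta_t'$ satisfies~\eqref{3.7}. Then $|\zeta_t'-\zeta_t|\lesssim\sigma e^{\chi t}$ by~\eqref{3.19}. Since $A_t$ has zero trace, \eqref{3.9} gives
$$
\zeta_T\wedge\zeta_T'=\int_0^T\zeta_t\wedge(A_t'-A_t)\zeta_t'\,dt
=\theta\sigma\int_0^Te^{-\gamma t}\,\zeta_t\wedge\Gamma_t\zeta_t\,dt+\tO(\sigma R^\alpha+\sigma^2).
$$
The left-hand side is $\tO(e^{-2\chi T})=\tO(\sigma R^\alpha)$. Because $p_t\cdot\zeta_t=p\cdot\zeta$, the integrand has a sign:
$$
\zeta_t\wedge\Gamma_t\zeta_t=\int\hat F(p)\frac{(p\cdot\zeta)^2}{|p_t|^2}\,dp\ge c\,e^{-Ct}.
$$
The integral is thus bounded below by a positive constant, and $|\theta|\lesssim R^\alpha$.
\end{proof}

\section{Proof of Theorem~\ref{t2.1}}
\label{s4}
We first prove Theorem~\ref{t2.5}. Then we show that the Markov operator is a contraction on a compact invariant set, and finally we pass to general initial states.

\subsection{Proof of Theorem~\ref{t2.5}}
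\label{s4.1}
Let $\nu=0$. Let $K_1$ be the set of states that can be reached from~$K$ at integer times with kicks of $C^1$ norm at most $B+1$. It is invariant under such kicks. By Proposition~\ref{p2.3}, all the corresponding solutions are bounded in some~$C^\alpha$, $\alpha\in(0,1)$, and satisfy $\|\nabla u\|_\infty\le\lambda$. For $q\ge0$ put
$$
G_q(n)=\sup\bigl\{\E\,|\zeta_n|^{-q}:\ \omega_0\in K_1,\ x_0\in\T^2,\ |\zeta|=1\bigr\}.
$$
By the Markov property, $G_q$ is submultiplicative. Hence the limit
$$
\Lambda(q)=\lim_{n\to\infty}n^{-1}\log G_q(n)=\inf_{n\ge1}n^{-1}\log G_q(n)
$$
exists, and $G_q(n)\le e^{\Lambda(q)n+o(T)}$ for $n\le T$. The function $\Lambda(q)$ is finite and convex, and $\Lambda(0)=0$. We must show that $\Lambda:=\Lambda(2)\le0$. Suppose that $\Lambda>0$, and let $\chi\ge\Lambda/2$ be the right derivative of $\Lambda(q)$ at $q=2$.

\smallskip
{\it Step 1: Trajectories with a constant rate of contraction}. We claim that for every $\e>0$ and every large~$T$ there are $\omega_0\in K_1$, $x_0$ and~$\zeta$ with the following property. Let
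$$
\aA=\bigl\{\,\bigl|\log|\zeta_n|+\chi n\bigr|\le\e T\text{ for }n=0,\dots,T\,\bigr\},
$$
and let $\NN_n\in\FF_{n+1}$, $0\le n<T$, be any events with $\IP(\NN_n\,|\,\FF_n)\le e^{-\e T}$. Then
\begin{equation}\label{4.1}
\IP\Bigl(\aA\setminus\bigcup_{n<T}\NN_n\Bigr)\ge\tfrac14e^{(\Lambda-2\chi-3\e)T}.
\end{equation}

Choose $h\in(0,1)$ so small that $\Lambda(2+2h)\le\Lambda+2h\chi+h\e/2$, and let $q=2+h$. By convexity, $\Lambda(q)\ge\Lambda+h\chi$. Take initial data for which $\E|\zeta_T|^{-q}\ge\frac12e^{\Lambda(q)T}$. By the Markov property at time~$n$,
\begin{align*}
\E\bigl(|\zeta_T|^{-q};\,|\zeta_n|<e^{-\chi n-\e T}\bigr)&\le e^{-h(\chi n+\e T)}G_{2+2h}(n)\,G_q(T-n),\\
\E\bigl(|\zeta_T|^{-q};\,|\zeta_n|>e^{-\chi n+\e T}\bigr)&\le e^{h(\chi n-\e T)}G_2(n)\,G_q(T-n),\\
\E\bigl(|\zeta_T|^{-q};\,\NN_n\bigr)&\le e^{q\lambda-\e T}G_q(n)\,G_q(T-n-1).
\end{align*}
Each right-hand side is at most $\exp(\Lambda(q)T-h\e T/2+o(T))$. For large~$T$, the event in~\eqref{4.1} therefore contributes at least $\frac14e^{\Lambda(q)T}$ to $\E|\zeta_T|^{-q}$. On this event $|\zeta_T|^{-q}\le e^{q(\chi+\e)T}$, and \eqref{4.1} follows.

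From now on we let $\e$ tend to zero sufficiently slowly as $T\to\infty$. Then \eqref{3.7} holds on~$\aA$ with some $\e_T\to0$, and the right-hand side of~\eqref{4.1} is $e^{(\Lambda-2\chi)T+o(T)}$. We use the parameters~\eqref{3.5} with
$$
\kappa=\tfrac1{20}\min(\Lambda,2\gamma)\le\chi/10,
$$
and we put $\Lambda_1=\max(\Lambda-2\gamma,0)+\kappa=\Lambda-19\kappa$.

\smallskip
{\it Step 2: A controlled perturbation of the noise}. Fix an integer~$T_0$ such that $6e^{-2\gamma T_0}G_2(T_0)\le e^{\Lambda_1T_0}$. Let $N$ be given by Proposition~\ref{p2.4} for the time~$T_0$ and the $1$-neighbourhood of~$K_1$ in the $C^1$ norm. Neither $T_0$ nor~$N$ depends on~$T$.

For $\theta\in[0,1]$ we define new kicks~$\eta_n^\theta$, $0\le n<T$, and the corresponding solution~$\omega^\theta$ issued from~$\omega_0$. Write $w_l=\omega^\theta(lT_0)-\omega(lT_0)$, and let $\EE_l$ be the event that $\|w_i\|\le\sigma R^3$ for $1\le i\le l$. We set
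$$
\eta_0^\theta=\eta_0+\theta\sigma f(\cdot-x_0),\qquad\eta^\theta_{lT_0}=\eta_{lT_0}-I_{\EE_l}\sP_Nw_l\quad(l\ge1),
$$
and leave the other kicks unchanged. For large~$T$ all corrections have $C^1$ norm at most~$1$, so that $\omega^\theta(n)\in K_1$.

By~\eqref{3.6}, $\|f\|\le CL^{-2}$, and \eqref{2.1} gives $\|w_1\|\le C\sigma L^{-2}$. Proposition~\ref{p2.4}, applied to $\omega(lT_0)$ and $\omega^\theta(lT_0)-\sP_Nw_l$, shows that
$$
\E\bigl(\|w_{l+1}\|^2;\EE_l\bigr)\le e^{\Lambda_1T_0}\,\E\bigl(\|w_l\|^2;\EE_{l-1}\bigr).
$$
Let $\EE^\theta=\EE_{\lfloor T/T_0\rfloor}$. By Chebyshev's inequality,
\begin{equation}\label{4.2}
1-\IP(\EE^\theta)\lesssim L^{-4}R^{-6}e^{\Lambda_1T}=R^{-7-\alpha}e^{(\Lambda_1-2\chi)T}\le e^{(\Lambda-2\chi-11\kappa)T}.
\end{equation}
This is negligible compared with~\eqref{4.1}. On~$\EE^\theta$, in view of~\eqref{2.1}, the pair $(\omega,\omega^\theta)$ satisfies~\eqref{3.8} with a constant independent of~$T$.

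\smallskip
{\it Step 3: The cost of the control}. Consider the map $\Theta_\theta:(\eta_n)_{n<T}\mapsto(\eta_n^\theta)_{n<T}$. It shifts the vector $\xi_n=(\xi_{nk})_{|k|\le2L}$ by an $\FF_n$-measurable vector~$h_n$ and does not change the other coordinates. In particular, it is an injective Borel map. The function $f(\cdot-x_0)$ has $O(L^2)$ non-zero coefficients, each of size $O(L^{-2})$, at frequencies $|k|\le2L$. Hypothesis~(H2) therefore gives the following bounds for the Euclidean norms:
$$
|h_0|\le C\sigma L\cdot L^{-2}\cdot L^5=CR,\qquad|h_n|\le C\sigma R^3\quad(n\ge1).
$$
This is the only place where the exponent~$5$ is used. Let $\pi$ be the density of~$\xi_n$, and let
$$
\NN_n=\bigl\{\pi(\xi_n+h_n)<(1-T^{-1})\pi(\xi_n)\bigr\}.
$$
By Proposition~\ref{p5.2}, $\IP(\NN_n\,|\,\FF_n)\le CT|h_n|\le CTR$, so Step~1 applies to these events. Put $\aA_\theta=(\aA\cap\EE^\theta)\setminus\bigcup_n\NN_n$. By Fubini's theorem, a triangular shift preserves the Lebesgue measure in the shifted coordinates. Using also~\eqref{4.1} and~\eqref{4.2}, we obtain
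\begin{equation}\label{4.3}
\IP\bigl(\Theta_\theta(\aA_\theta)\bigr)\ge(1-T^{-1})^T\,\IP(\aA_\theta)\gtrsim e^{(\Lambda-2\chi)T},
\end{equation}
uniformly in $\theta\in[0,1]$.

\smallskip
{\it Step 4: Counting}. By the first assertion of Proposition~\ref{p3.1}, all the sets $\Theta_\theta(\aA_\theta)$ are contained in a single event $\CC=\{|\zeta_{T_1}|\le e^{-\chi T_1+o(T)}\}$. By Chebyshev's inequality,
\begin{equation}\label{4.4}
\IP(\CC)\lesssim e^{-2\chi T_1}G_2(T_1)\lesssim\exp\Bigl(\bigl(\Lambda-2\chi+\alpha\kappa-\tfrac{\alpha\kappa\Lambda}{2\chi}\bigr)T\Bigr).
\end{equation}
Suppose that $\Theta_\theta(\eta)=\Theta_{\theta'}(\eta')$ for some $\eta\in\aA_\theta$ and $\eta'\in\aA_{\theta'}$. The solutions with the kicks $\eta$ and~$\eta'$ both satisfy~\eqref{3.7}. By the triangle inequality, they satisfy~\eqref{3.8} with $\theta-\theta'$ in place of~$\theta$. The second assertion of Proposition~\ref{p3.1} gives $|\theta-\theta'|\lesssim R^\alpha$. Hence we can choose $e^{\alpha\kappa T-o(T)}$ values of~$\theta$ for which the sets $\Theta_\theta(\aA_\theta)$ are disjoint. By~\eqref{4.3},
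$$
\IP(\CC)\gtrsim e^{(\Lambda-2\chi+\alpha\kappa)T}.
$$
Since $\Lambda>0$, this contradicts~\eqref{4.4} for large~$T$. \qed

\subsection{Squeezing and recurrence}
\label{s4.2}
Let $K_0$ be the set in Proposition~\ref{p2.3} with $B_1=B$. Let $\XX_\nu$ be the closure of the set of states that can be reached from~$K_0$ at integer times with viscosity~$\nu$ and kicks of $C^1$ norm at most~$B$. The union~$\XX$ of the sets~$\XX_\nu$ is regular. Each~$\XX_\nu$ is compact and, by~\eqref{2.1}, invariant. It therefore carries a stationary measure~$\mu_\nu$. We denote the Markov semigroup by~$\PPPP_n$.

Let $K$ be the $1$-neighbourhood of~$\XX$ in the $C^1$ norm. By Theorem~\ref{t2.5}, there is~$T$ such that $6e^{-2\gamma T}G(T,\omega_0)\le\frac1{16}$ on~$K$. Take $N$ from Proposition~\ref{p2.4}, and let $m\ge N$. No constant below depends on $\nu$ or~$m$. For a small $\delta>0$ we endow $\XX_\nu$ with the metric
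$$
D(\omega_0,\omega_0')=\min\bigl(1,\delta^{-1}\|\omega_0-\omega_0'\|\bigr).
$$
Let $F$ be $1$-Lipschitz for~$D$.

Suppose first that $w_0=\omega_0'-\omega_0$ satisfies $\|w_0\|<\delta$. If $\delta$ is small, then $\omega_0''=\omega_0'-\sP_Nw_0$ belongs to~$K$, and $\sP_N\omega_0''=\sP_N\omega_0$. Starting from~$\omega_0''$ instead of~$\omega_0'$ amounts to shifting the first kick by $-\sP_Nw_0$. Propositions~\ref{p5.2} and~\ref{p2.4} give, respectively,
$$
|\PPPP_TF(\omega_0')-\PPPP_TF(\omega_0'')|\le C_1\|w_0\|,\qquad|\PPPP_TF(\omega_0'')-\PPPP_TF(\omega_0)|\le\frac{\|w_0\|}{4\delta},
$$
where $C_1$ does not depend on~$\delta$. Taking $\delta\le(4C_1)^{-1}$, we get
\begin{equation}\label{4.5}
|\PPPP_TF(\omega_0')-\PPPP_TF(\omega_0)|\le\tfrac12D(\omega_0,\omega_0')\quad\text{if }D(\omega_0,\omega_0')<1 .
\end{equation}
The oscillation of~$F$ is at most~$1$, so it follows that $\PPPP_T$ does not increase Lipschitz constants. Hence \eqref{4.5} also holds for~$\PPPP_{lT}$ with any $l\ge1$.

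For the remaining pairs we use the inequality $\|\omega(n+1)\|\le e^{-\gamma}(\|\omega(n)\|+\|\eta_n\|)$. By~(H1), the origin lies in the support of the law of~$\eta_n$. Thus there are $l\ge1$ and $p\in(0,1)$ such that, with probability at least~$p$, all solutions issued from~$\XX_\nu$ satisfy $\|\omega(lT)\|\le\delta/4$. The oscillation of $\PPPP_{lT}F$ is then at most $1-p/2$.

We have shown that $\PPPP_{lT}$ multiplies Lipschitz constants for~$D$ by at most $1-p/2$. The metric~$D$ is equivalent to the norm on~$\XX$. Therefore, for any~$F$ that is $1$-Lipschitz on~$H$,
\begin{equation}\label{4.6}
\Bigl|\PPPP_nF(\omega_0)-\int F\,d\mu_\nu\Bigr|\le Ce^{-cn},\qquad\omega_0\in\XX_\nu .
\end{equation}

\subsection{General initial states and the inviscid limit}
\label{s4.3}
Let $\omega_0\in L^\infty$. From time~$n$ on, we compare the solution with one issued from a nearest point of the closure of~$K_0$. Proposition~\ref{p2.3}(ii), \eqref{2.1} and~\eqref{4.6} give
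$$
\Bigl|\PPPP_{n+j}F(\omega_0)-\int F\,d\mu_\nu\Bigr|\le C(1+\|\omega_0\|_\infty)e^{\lambda j-cn}+Ce^{-cj}.
$$
Taking for~$j$ a small fixed fraction of $n+j$, we obtain~\eqref{1.4}. Since this convergence holds for every $\omega_0\in L^\infty$, the stationary measure is unique.

Finally, consider the solutions with viscosities $\nu$ and~$0$ that start from zero and have the same kicks. As in~\eqref{3.4}, their distance at time~$n$ is at most $Ce^{Cn}\sqrt\nu$. By~\eqref{1.4}, the left-hand side of~\eqref{1.5} is at most $Ce^{-cn}+Ce^{Cn}\sqrt\nu$ for every~$n$. It remains to take for~$n$ a small multiple of $\log(1/\nu)$. Theorem~\ref{t2.1} is proved. \qed

\section{Appendix}
\label{s5}
\subsection{H\"older estimates: proof of Proposition~\ref{p2.3}}
\label{s5.1}
Let $D_0=e\cdot\operatorname{diam}\T^2$. For a continuous function~$g$ and $\ell\ge0$, set
$$
\Omega_g(\ell)=\sup\{|g(x)-g(y)|:|x-y|\le D_0e^{-\ell}\}.
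$$
This function is non-increasing and is constant on $[0,1]$. There is an absolute constant~$C_*$ such that
\begin{equation}\label{5.1}
|\KK*g(x)-\KK*g(y)|\le C_*|x-y|\int_0^\ell\Omega_g(\ell')\,d\ell'\quad\text{if }|x-y|=D_0e^{-\ell}.
\end{equation}
Indeed, write the difference as $\int(\KK(x-z)-\KK(y-z))(g(z)-g(x))\,dz$. The region $|z-x|\le2|x-y|$ contributes at most $C|x-y|\Omega_g(\ell-1)$, and $\Omega_g(\ell-1)\le\int_0^\ell\Omega_g$. In the remaining region the kernel is bounded by $C|x-y||z-x|^{-2}$.

Solutions depend continuously in~$H$ on initial states that are bounded in~$L^\infty$. We may therefore assume that $\omega_0$ is H\"older continuous in~(ii) as well. By the maximum principle,
\begin{equation}\label{5.2}
\|\omega(t)\|_\infty\le e^{-\gamma t}\|\omega_0\|_\infty+B_2,\qquad B_2=B_1/(1-e^{-\gamma}).
\end{equation}

\smallskip
{\it Step 1: A Lyapunov functional}. Write $\Omega(t,\ell)=\Omega_{\omega(t)}(\ell)$ and $S(t,\ell)=C_*\int_0^\ell\Omega(t,\ell')\,d\ell'$. Let $\Psi_{s,t}$ be the flow of the equation $\dot\ell=S(t,\ell)$. It is an increasing diffeomorphism of $[0,\infty)$, and $\Psi_{s,t}(\ell)\ge\ell$.

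Consider two trajectories of the stochastic flow in~\eqref{3.1}, driven by the same Brownian path, at a distance $D_0e^{-\ell(t)}$. By~\eqref{5.1}, $\dot\ell\le S(t,\ell)$, and so $\ell(t)\le\Psi_{s,t}(\ell(s))$. Let $n<t\le n+1$, $a=e^{-\gamma(t-n)}$ and $y=\Omega(n+,\ell)$. Formula~\eqref{3.1} shows that
\begin{equation}\label{5.3}
\Omega(t,\Psi_{n,t}(\ell))\le ay .
\end{equation}
It follows that
$$
\p_\ell\Psi_{n,t}(\ell)=\exp\Bigl(C_*\int_n^t\Omega(\tau,\Psi_{n,\tau}(\ell))\,d\tau\Bigr)\le\exp\bigl(C_*(1-a)y/\gamma\bigr).
$$
The function $h(y)=y\exp(C_*y/\gamma)$ is chosen so that these two inequalities give
$$
h\bigl(\Omega(t,\Psi_{n,t}(\ell))\bigr)\,\p_\ell\Psi_{n,t}(\ell)\le a\,h(y).
$$
Integrating in~$\ell$, we see that $I(t,\ell)=\int_0^\ell h(\Omega(t,\ell'))\,d\ell'$ satisfies $I(t,\ell)\le a\,I(n+,\ell)$. A kick increases $\Omega$ by at most $B_1D_0e^{-\ell}$. By~\eqref{5.2}, it increases~$I$ by at most a constant. Since $h(y)\ge y$, we conclude that
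\begin{equation}\label{5.4}
S(t,\ell)\le C_*e^{-\gamma t}I(0,\ell)+C,
\end{equation}
where $C$ depends only on $\gamma$, $B_1$ and a bound for $\|\omega_0\|_\infty$.

\smallskip
{\it Step 2: Conclusion}. Suppose that $S(\tau,\ell)\le\lambda$ for $s\le\tau\le t$. Then $\Psi_{\tau,t}^{-1}(\ell)\ge(\ell-\lambda(t-\tau))_+$. Iterating~\eqref{5.3}, for an integer~$s$ and $0<\alpha\le\min(\frac12,\frac\gamma{2\lambda})$ we obtain
\begin{align}
\Omega(t,\ell)&\le e^{-\gamma(t-s)}\Omega\bigl(s,(\ell-\lambda(t-s))_+\bigr)+B_1D_0\sum_{s\le n<t}e^{-\gamma(t-n)-\alpha(\ell-\lambda(t-n))}\notag\\
&\le e^{-\gamma(t-s)}\Omega\bigl(s,(\ell-\lambda(t-s))_+\bigr)+Ce^{-\alpha\ell}.\label{5.5}
\end{align}

In case~(i), $\Omega(0,\ell)\le Ce^{-\alpha\ell}$ for small~$\alpha$. Hence $I(0,\infty)$ is bounded, and so is~$S$ by~\eqref{5.4}. Inequality~\eqref{5.5} with $s=0$ gives $\Omega(t,\ell)\le Ce^{-\alpha\ell}$, as required.

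In case~(ii), assume first that $\|\omega_0\|_\infty\le B_2+1$. Then $I(0,\ell)\le C\ell$. By~\eqref{5.4}, $S(\tau,\ell)$ is bounded, uniformly in~$n$, for $\tau\ge\lfloor n/2\rfloor$ and $\ell\le n$. Using~\eqref{5.5} with $s=\lfloor n/2\rfloor$ and the monotonicity of~$\Omega$, we get
$$
|\omega(n,x)-\omega(n,y)|\le C|x-y|^\alpha+Ce^{-cn}.
$$
The function $\inf_y(\omega(n,y)+C|x-y|^\alpha)$, with its mean subtracted, belongs to a fixed ball~$K_0$ of~$C^\alpha$ and differs from $\omega(n)$ by $O(e^{-cn})$. By~\eqref{5.2}, a general solution enters the ball $\|\omega\|_\infty\le B_2+1$ within time $1+\gamma^{-1}\log(1+\|\omega_0\|_\infty)$. This proves~(ii), with $c\le\gamma$. \qed

\subsection{High frequencies under random diffeomorphisms}
\label{s5.2}
\begin{proposition}\label{p5.1}
For any $\alpha\in(0,1)$ and $C_0>0$ there is~$N$ with the following property. Let $\Phi$ be a random diffeomorphism of~$\T^2$ with $\det D\Phi=1$ and $\|D\Phi\|_{C^\alpha}\le C_0$. Suppose that $\E|D\Phi(x)\zeta|^{-2}\le G$ for all~$x$ and all unit vectors~$\zeta$. Then
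$$
\E\,\|w\circ\Phi^{-1}\|^2\le(2G+1)\|w\|^2\quad\text{for all $w\in H$ with $\sP_Nw=0$}.
$$
\end{proposition}

\begin{proof}
Let $\|w\|=1$ and $g=\nabla\Delta^{-1}w$. Then $\|g\|_{L^2}=1$ and $\|g\|_{H^{-1}}\le N^{-1}$. Take a finite smooth partition of unity $\sum_i\phi_i^2=1$ and points $x_i\in\supp\phi_i$, and let $M_i=D\Phi(x_i)$. The partition can be chosen, depending only on $\alpha$ and~$C_0$, so that $|D\Phi(x)M_i^{-1}|^2\le2$ on $\supp\phi_i$. Let $\Pi_i$ be the Fourier multiplier with the matrix symbol
$$
\Pi_i(k)=\frac{(M_i^\top M_i)^{-1}kk^\top}{|M_i^{-\top}k|^2},\qquad\Pi_i(0)=0 .
$$
Then $\diver\Pi_ig=w$ and $|M_i\Pi_i(k)|=|k|/|M_iJk|$. The field $\tilde g=\sum_i\phi_i^2\Pi_ig$ satisfies
$$
\diver\tilde g-w=\sum_i\nabla(\phi_i^2)\cdot\Pi_ig,
$$
and the norm of the right-hand side in~$H$ is $O(N^{-1})$. By~\eqref{3.2} and convexity,
$$
\|w\circ\Phi^{-1}\|^2\le\|D\Phi\,\tilde g\|_{L^2}^2+O(N^{-1})\le2\sum_i\|\phi_iM_i\Pi_ig\|_{L^2}^2+O(N^{-1}).
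$$
The symbols are homogeneous of degree zero and uniformly smooth on the unit circle. Hence the commutators $[\phi_i,\Pi_i]$ are uniformly bounded from $H^{-1}$ to~$L^2$, and we may replace $\phi_i\Pi_ig$ by $\Pi_i(\phi_ig)$ at the price of another error $O(N^{-1})$. The functions $\phi_ig$ are deterministic, so Parseval's identity gives
$$
\sum_i\E\,\|M_i\Pi_i(\phi_ig)\|_{L^2}^2\le G\sum_i\|\phi_ig\|_{L^2}^2=G .
$$
It remains to take $N$ large.
\end{proof}

\subsection{Shifts of product measures}
\label{s5.3}
The following standard estimate matters here because its constant does not depend on the dimension.

\begin{proposition}\label{p5.2}
Let $\rho$ be a probability density with $\sqrt\rho\in H^1(\R)$, and let $\pi(\xi)=\prod_{i=1}^d\rho(\xi_i)$. Then, for all $h\in\R^d$,
$$
\int_{\R^d}|\pi(\xi+h)-\pi(\xi)|\,d\xi\le2\,\|(\sqrt\rho)'\|_{L^2}\,|h| .
$$
\end{proposition}

\begin{proof}
By the Cauchy--Schwarz inequality, the left-hand side is at most
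$$
2\|\sqrt\pi(\cdot+h)-\sqrt\pi\|_{L^2}\le2\|h\cdot\nabla\sqrt\pi\|_{L^2}.
$$
Since $\int\sqrt\rho\,(\sqrt\rho)'=0$, the partial derivatives of $\sqrt\pi$ are orthogonal in~$L^2$. Each of them has norm $\|(\sqrt\rho)'\|_{L^2}$.
\end{proof}

\addcontentsline{toc}{section}{Bibliography}
\begin{thebibliography}{99}

\bibitem{BFZ} R.~Bai, C.~Feng, and H.~Zhao, \emph{Exponential mixing for 2D stochastic damped Euler equation driven by bounded noise}, arXiv:2606.29352.

\bibitem{BS} P.~Baxendale and D.~Stroock, \emph{Large deviations and stochastic flows of diffeomorphisms}, Probab. Theory Related Fields \textbf{80} (1988).

\bibitem{BFP} J.~Bedrossian, P.~Flynn, and S.~Punshon-Smith, \emph{Negative regularity mixing for random volume preserving diffeomorphisms}, arXiv:2410.19251.

\bibitem{BF14} H.~Bessaih and B.~Ferrario, \emph{Inviscid limit of stochastic damped 2D Navier--Stokes equations}, Nonlinearity \textbf{27} (2014).

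\bibitem{BF20} H.~Bessaih and B.~Ferrario, \emph{Invariant measures for stochastic damped 2D Euler equations}, Comm. Math. Phys. \textbf{377} (2020).

\bibitem{BKL} J.~Bricmont, A.~Kupiainen, and R.~Lefevere, \emph{Exponential mixing of the 2D stochastic Navier--Stokes dynamics}, Comm. Math. Phys. \textbf{230} (2002).

\bibitem{CGV} P.~Constantin, N.~Glatt-Holtz, and V.~Vicol, \emph{Unique ergodicity for fractionally dissipated, stochastically forced 2D Euler equations}, Comm. Math. Phys. \textbf{330} (2014).

\bibitem{DD} J.~DeWitt and D.~Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, preprint (2025).

\bibitem{EMS} W.~E, J.~C.~Mattingly, and Ya.~Sinai, \emph{Gibbsian dynamics and ergodicity for the stochastically forced Navier--Stokes equation}, Comm. Math. Phys. \textbf{224} (2001).

\bibitem{FM} F.~Flandoli and B.~Maslowski, \emph{Ergodicity of the 2-D Navier--Stokes equation under random perturbations}, Comm. Math. Phys. \textbf{172} (1995).

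\bibitem{FP} C.~Foia\c s and G.~Prodi, \emph{Sur le comportement global des solutions non-stationnaires des \'equations de Navier--Stokes en dimension~2}, Rend. Sem. Mat. Univ. Padova \textbf{39} (1967).

\bibitem{FV} S.~Friedlander and M.~M.~Vishik, \emph{Instability criteria for the flow of an inviscid incompressible fluid}, Phys. Rev. Lett. \textbf{66} (1991).

\bibitem{HM06} M.~Hairer and J.~C.~Mattingly, \emph{Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing}, Ann. of Math. \textbf{164} (2006).

\bibitem{HM08} M.~Hairer and J.~C.~Mattingly, \emph{Spectral gaps in Wasserstein distances and the 2D stochastic Navier--Stokes equations}, Ann. Probab. \textbf{36} (2008).

\bibitem{KTW} K.~H.~Karlsen, H.~Tang, and F.-Y.~Wang, \emph{Stochastic Euler equations with pseudo-differential noise: continuous and discontinuous perturbations in compressible and incompressible flows}, arXiv:2605.16963.

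\bibitem{KS00} S.~Kuksin and A.~Shirikyan, \emph{Stochastic dissipative PDEs and Gibbs measures}, Comm. Math. Phys. \textbf{213} (2000).

\bibitem{KS01} S.~Kuksin and A.~Shirikyan, \emph{A coupling approach to randomly forced nonlinear PDE's.~I}, Comm. Math. Phys. \textbf{221} (2001).

\bibitem{KS12} S.~Kuksin and A.~Shirikyan, \emph{Mathematics of Two-Dimensional Turbulence}, Cambridge University Press, 2012.

\bibitem{Kup} A.~Kupiainen, \emph{Ergodicity of two dimensional turbulence}, S\'eminaire Bourbaki, Ast\'erisque \textbf{339} (2011).

\bibitem{LXZ} Z.~Liu, S.~Xiang, and Z.~Zhang, \emph{Exponential mixing for the stochastic Navier--Stokes equation with localized noise}, arXiv:2608.28964.

\bibitem{Shi} A.~Shirikyan, \emph{Control and mixing for 2D Navier--Stokes equations with space-time localised noise}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015).

\bibitem{Weg} F.~Wegner, \emph{Bounds on the density of states in disordered systems}, Z.~Phys.~B \textbf{44} (1981).

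\bibitem{Yud} V.~I.~Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. \textbf{3} (1963).

\end{thebibliography}
\end{document}
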